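\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\n}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathsf E}
\newcommand{\D}{\mathsf D}
\newcommand{\1}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Marcinkiewicz--Schur multipliers]{A sharp endpoint estimate for Marcinkiewicz--Schur multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a noncommutative form of the endpoint theorem of Tao and Wright: a Schur multiplier satisfying the Marcinkiewicz condition maps $L\log^{1/2}L$ into weak $L_1$. Its completely bounded norm on the Schatten $p$-class is therefore at most a constant times $(p^2/(p-1))^{3/2}$. Both exponents are optimal. We also find the optimal growth of the weak type $(1,1)$ norm in terms of the Mikhlin constant, and the optimal exponents on $\Z^d$. The weak type $(1,1)$ bound builds on the block estimate of Hong, Wang, Wang and Xu for the off-diagonal terms of the noncommutative Calder\'on--Zygmund decomposition.
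\end{abstract}

\maketitle

\section{Introduction}

This paper determines how Schur multipliers of Marcinkiewicz type behave near the trace class.

We begin with the classical theory. Let $m:\Z\to\C$ be bounded, with uniformly bounded variation on the dyadic blocks $\{2^k\le|j|<2^{k+1}\}$. Marcinkiewicz \cite{Ma} proved that the Fourier multiplier $T_m$ is bounded on $L_p(\T)$ for $1<p<\infty$. The symbol may jump inside every block, so the kernel is rough, and $T_m$ need not be of weak type $(1,1)$. Bourgain \cite{Bo89} showed that the Littlewood--Paley square function with sharp cutoffs has norm of order $(p-1)^{-3/2}$ as $p\to1$. The endpoint problem was settled on the real line by Tao and Wright \cite{TW}. They proved that Marcinkiewicz multipliers map $L\log^{1/2}L$ locally into $L_{1,\infty}$ and have $L_p$-norm $O((p-1)^{-3/2})$, and that neither exponent can be lowered. A global form of the endpoint inequality is given in \cite{BCPV}.

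We study the same question for matrices. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and put
\[
\n=B(\ell_2(\Z))\,\bar\otimes\,\M,\qquad \varphi=\operatorname{Tr}\otimes\tau .
\]
When $\M=\C$, the space $L_p(\n)$ is the Schatten $p$-class. We write $\varphi(|f|>\lambda)$ for $\varphi(\chi_{(\lambda,\infty)}(|f|))$ and $\|f\|_{1,\infty}=\sup_{\lambda>0}\lambda\,\varphi(|f|>\lambda)$; see \cite{FK} for the basic properties of these quantities. A bounded symbol $M:\Z^2\to\C$ defines the Schur multiplier
\[
S_Mf=\big(M(x,y)f_{xy}\big)_{x,y\in\Z},
\]
which has norm at most $\|M\|_\infty$ on $L_2(\n)$. Set
\[
\delta_M(x,y)=|M(x,y+1)-M(x,y)|+|M(y+1,x)-M(y,x)|
\]
and
\[
V(M)=\|M\|_\infty+\sup_{x\in\Z,\,k\ge0}\ \sum_{y:\,2^k\le|x-y|<2^{k+1}}\delta_M(x,y),
\qquad
\Lambda(M)=\sup_{x,y}|x-y|\,\delta_M(x,y).
\]
The Marcinkiewicz condition is $V(M)<\infty$. The Mikhlin condition $\Lambda(M)<\infty$ is stronger.

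For Toeplitz symbols $M(x,y)=m(x-y)$ with $V(M)<\infty$, the $L_p$-boundedness of $S_M$ is due to Bourgain \cite{Bo86}. Chuah, Liu and Mei \cite{CLM} extended it to all symbols with $V(M)<\infty$, with a bound of order $(p^2/(p-1))^3$. Independently, Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT} proved the H\"ormander--Mikhlin theorem for Schur multipliers. Both results are discussed in \cite{Pa26}.

The theory at $p=1$ starts with Parcet's noncommutative Calder\'on--Zygmund decomposition \cite{Pa09}, later simplified in \cite{CCP}. Weak type $(1,1)$ estimates were recently obtained for rough singular integrals by Lai \cite{Lai}, by Cao, Li and Wu \cite{CLW} and by Hong, Wang, Wang and Xu \cite{HWWX}, and for H\"ormander--Mikhlin Schur multipliers by Tian \cite{Ti}. These results do not cover the Marcinkiewicz class, where the weak type $(1,1)$ inequality is false. As far as we know, the correct endpoint estimate and the correct growth in $p$ have remained open for this class, even for Toeplitz symbols. The usual argument cannot reach the exponent $3/2$. It pays a factor $(p-1)^{-1}$ for a square function and another for the jumps of the symbol.

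The following theorem answers both questions.

\begin{thm}\label{thm:main}
Suppose that $V(M)\le1$, and let
\[
\Phi(t)=t\log^{1/2}\big(e+\min\{t,\Lambda(M)\}\big),
\]
where $\Lambda(M)=\infty$ is allowed. Then for all $f\in L_1(\n)\cap L_2(\n)$ and $\lambda>0$,
\begin{equation}\label{eq:main}
\varphi(|S_Mf|>\lambda)\le C\,\varphi\big(\Phi(|f|/\lambda)\big).
\end{equation}
\end{thm}

\begin{cor}\label{cor:main}
Suppose that $V(M)\le1$.
\begin{enumerate}[\rm(i)]
\item For $1<p<\infty$,
\[
\|S_M:L_p(\n)\to L_p(\n)\|\le C\Big(\frac{p^2}{p-1}\Big)^{3/2}.
\]
\item If $\M=\C$, the singular values of $S_Mf$ satisfy
\[
s_j(S_Mf)\le C\,\frac{\sqrt{\log(j+1)}}{j}\,\|f\|_1,\qquad j\ge1.
\]
\item If $\Lambda(M)<\infty$, then $\|S_Mf\|_{1,\infty}\le C\log^{1/2}(e+\Lambda(M))\,\|f\|_1$.
\end{enumerate}
Each bound is of optimal order, already for $\M=\C$ and Toeplitz symbols.
\end{cor}

Part (iii) refines the one-dimensional case of Tian's theorem, where the bound is linear in the Mikhlin norm. We also obtain the operator-valued Tao--Wright theorem.

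\begin{cor}\label{cor:fourier}
Let $\tau$ be finite, and suppose that $M(x,y)=m(x-y)$ satisfies $V(M)\le1$. Then \eqref{eq:main} and Corollary \ref{cor:main} {\rm(i), (iii)} hold, with absolute constants, for $T_m$ acting on trigonometric polynomials in $L_\infty(\T)\bar\otimes\M$.
\end{cor}

One step of the proof uses an idea from \cite{HWWX}. If the off-diagonal terms of the Calder\'on--Zygmund decomposition are estimated one at a time, a logarithm is lost. If all the terms in a block of length $B$ are added first, they telescope, and the total cost is linear in $B$. The lengths $B$ are then taken to be powers of $2$. Our argument has three steps.

\smallskip
(i) After a reduction to a dyadic model, $S_M$ is a sum of operators $S_{M_k}$, each acting on one martingale difference. Lemma \ref{lem:column} bounds $\sum_kS_{M_k}F_k$ in weak $L_1$ by the $L_1$-norm of $(\sum_k|F_k|^2)^{1/2}$. Only the $k$-th difference of $F_k$ is seen by $S_{M_k}$, so we are free to choose the rest of $F_k$ to make this norm small. That freedom is the key to the scalar argument of Tao and Wright.

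\smallskip
(ii) For the values of $f$ above $\Lambda(M)\lambda$ we use the estimate of \cite[Lemma~2.2(ii)]{HWWX}, in the form of Lemma \ref{lem:window}. The symbol essentially sees only $B\approx\log\Lambda(M)$ stopping times at each scale. We add the corresponding bad terms and use the \emph{same} sum as $F_k$ for $B$ consecutive values of $k$. The square function then costs $B^{1/2}$ rather than $B$.

\smallskip
(iii) For the remaining values there is no such restriction on the stopping times. We split according to the height of $f$ instead, and treat together all the values between $2^{B/2}\lambda$ and $2^B\lambda$. This requires a new decomposition, Theorem \ref{thm:soft}. The corners cut out by projections are replaced by products $\gamma_kf$ and $f\gamma_k$, and the quantity that telescopes is an entropy. Its total is again linear in $B$, and the square function again costs $B^{1/2}$.

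\smallskip
Section \ref{sec:cz} contains the two decompositions. Section \ref{sec:int} gives the estimates for dyadic symbols, and Section \ref{sec:proof} proves the results above. The Appendix treats $\Z^d$, where the optimal exponents are $d-1/2$ and $d+1/2$.

The letter $C$ stands for an absolute constant that may change at each occurrence. In the Appendix it may depend on $d$.

\section{Two noncommutative Calder\'on--Zygmund decompositions}\label{sec:cz}

In this section and the next, $\tau$ is finite, $X$ is a finite set and $\n=B(\ell_2(X))\otimes\M$. We are given partitions $\Q_0,\dots,\Q_n$ of $X$ such that $\Q_0$ consists of the singletons, $\Q_n=\{X\}$, and each member of $\Q_k$ is the union of two members of $\Q_{k-1}$. Scalar functions on $X$ are identified with diagonal matrices. Put
\[
\E_kf=\sum_{Q\in\Q_k}\1_Qf\1_Q,\qquad \n_k=\E_k\n,\qquad \D_k=\E_k-\E_{k-1},
\]
and write $f_k=\E_kf$ and $df_k=\D_kf$. Thus $\D_k$ keeps the entries indexed by the set $\Delta_k$ of pairs that lie in one member of $\Q_k$ but in two different members of $\Q_{k-1}$.

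Let $u_k$ be a function equal to $1$ on one half of each $Q\in\Q_k$ and to $-1$ on the other. An element $z\in\n_k$ belongs to $\n_{k-1}$ exactly when $u_kzu_k=z$, and to $\D_k\n$ exactly when $u_kzu_k=-z$. Consequently,
\begin{equation}\label{eq:parity}
(\D_k\n)(\D_k\n)\subset\n_{k-1}.
\end{equation}
If $f\ge0$, then $f_{k-1}-df_k=u_kf_ku_k\ge0$, so
\begin{equation}\label{eq:regular}
df_k\le f_{k-1},\qquad f_k\le2f_{k-1}.
\end{equation}

Fix a positive $f\in\n$. Its Cuculescu projections \cite{Cu} at height $1$ are $q_k=\1$ for $k<0$ and
\[
q_k=q_{k-1}\chi_{[0,1]}(q_{k-1}f_kq_{k-1}),\qquad 0\le k\le n.
\]
Set $p_k=q_{k-1}-q_k$ and $q=q_n$. For $0\le k\le n$ we have
\begin{equation}\label{eq:cuculescu}
q_k\in\n_k,\qquad q_kf_kq_k\le\1,\qquad p_kf_kq_k=0,\qquad p_k\le p_kf_kp_k.
\end{equation}
As in \cite{CCP}, we write
\begin{equation}\label{eq:hard}
f=p_0f_0p_0+g+b,\qquad g=qfq+\sum_{k=1}^np_kf_kp_k.
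\end{equation}
By \eqref{eq:regular} and \eqref{eq:cuculescu}, $0\le g\le2$ and $\varphi(g)\le\varphi(f)$. Hence
\begin{equation}\label{eq:good}
\|g\|_2^2\le2\|f\|_1,\qquad \varphi(\1-q)\le\sum_k\varphi(p_kf)\le\|f\|_1.
\end{equation}

The next lemma is the telescoping estimate from the proof of \cite[Lemma~2.2(ii)]{HWWX}, written for the present filtration. We include the proof.

\begin{lem}\label{lem:window}
For integers $a\le m$ with $0\le m\le n$, let $Z(a,m)=q_{a-1}(\E_mb)q_{a-1}$. Then
\[
\|Z(a,m)\|_1\le4\sum_{k=a}^m\varphi(p_kf).
\]
\end{lem}

\begin{proof}
Since $p_kf_kq_k=0$, we have $\E_{k-1}(q_kf_kq_k+p_kf_kp_k)=q_{k-1}f_{k-1}q_{k-1}$ for $k\ge1$. Applying this for $k=n,\dots,m+1$ gives
\[
\E_mb=f_m-q_mf_mq_m-\sum_{k=0}^mp_kf_kp_k.
\]
With $P=q_{a-1}-q_m\in\n_m$, it follows that
\[
Z(a,m)=Pf_mP-\sum_{k=\max\{a,0\}}^mp_kf_kp_k+Pf_mq_m+q_mf_mP.
\]
The first operator and the sum are positive, and each has trace $\varphi(Pf)$. By \eqref{eq:cuculescu}, $\varphi(P)\le\varphi(Pf)$, and so
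\[
\|Pf_mq_m\|_1\le\|P\|_2\,\|Pf_m^{1/2}\|_2\,\|f_m^{1/2}q_m\|_\infty\le\varphi(Pf).
\]
The last term is the adjoint of this one.
\end{proof}

We now give the second decomposition. It is a noncommutative counterpart of the square function lemma of Tao and Wright \cite{TW}, which is dual to the Chang--Wilson--Wolff inequality \cite{CWW}. For related exponential inequalities for matrix martingales see \cite{Tr,JZ}. The second derivative estimate in the proof is a standard comparison between two forms of the quantum Fisher information \cite{Pe}.

\begin{thm}\label{thm:soft}
Let $B\ge1$ and $0\le f\le2^B$. There are self-adjoint $\gamma_k\in\D_k\n$, $1\le k\le n$, such that $G=B^{-1}\sum_k\gamma_k$ and $F_k=\gamma_kf$ have the following properties.
\begin{enumerate}[\rm(i)]
\item $\D_kf=\D_k(G+F_k+F_k^*)$ for $1\le k\le n$.
\item $\|G\|_2^2\le C\|f\|_1$.
\item For $1\le r\le1+1/B$,
\[
\Big\|\Big(\sum_k|F_k|^2\Big)^{1/2}\Big\|_r\le CB^{1/2}\|f\|_1^{1/r}.
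\]
\end{enumerate}
\end{thm}

\begin{proof}
Put $\varepsilon=1/(2B)$ and $a_k=\varepsilon+f_k$, and define
\[
\gamma_k=\int_0^\infty e^{-ta_{k-1}}\,df_k\,e^{-ta_{k-1}}\,dt.
\]
Then $\gamma_k$ is a self-adjoint element of $\D_k\n$, and
\begin{equation}\label{eq:lyapunov}
df_k=a_{k-1}\gamma_k+\gamma_ka_{k-1}=B^{-1}\gamma_k+\gamma_kf_{k-1}+f_{k-1}\gamma_k.
\end{equation}
We have $\E_k(\gamma_kf)=\gamma_kf_{k-1}+\gamma_kdf_k$, and the last term belongs to $\n_{k-1}$ by \eqref{eq:parity}. Hence $\D_kF_k=\gamma_kf_{k-1}$, and (i) follows.

Let $I_k=\varphi(\gamma_kdf_k)$. Since $\gamma_k^2\in\n_{k-1}$, identity \eqref{eq:lyapunov} gives
\begin{equation}\label{eq:fisher}
I_k=B^{-1}\|\gamma_k\|_2^2+2\varphi(\gamma_k^2f).
\end{equation}
With $\eta(t)=t\log(t/\varepsilon)$, we claim that
\begin{equation}\label{eq:entropy}
I_k\le2\big[\varphi(\eta(a_k))-\varphi(\eta(a_{k-1}))\big].
\end{equation}

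To see this, write $a=a_{k-1}$, $z=df_k$ and $\phi(t)=\varphi(\eta(a+tz))$ for $0\le t\le1$. By \eqref{eq:regular}, $\varepsilon\le a+tz\le2a$. We have $\phi'(0)=\varphi(z\eta'(a))=0$, because $\eta'(a)\in\n_{k-1}$. The resolvent formula for the logarithm gives
\[
\phi''(t)=\int_0^\infty\varphi\big(z(s+a+tz)^{-1}z(s+a+tz)^{-1}\big)\,ds.
\]
If $R\ge R'\ge0$, then $\varphi(zRzR)\ge\varphi(zRzR')\ge\varphi(zR'zR')$. Therefore
\[
\phi''(t)\ge\int_0^\infty\varphi\big(z(s+2a)^{-1}z(s+2a)^{-1}\big)\,ds.
\]
For positive numbers $\alpha$ and $\beta$,
\[
\int_0^\infty\frac{ds}{(s+2\alpha)(s+2\beta)}\ge\int_0^\infty\frac{ds}{(s+\alpha+\beta)^2}=\frac1{\alpha+\beta}.
\]
Apply this to the commuting positive operators $L_a$ and $R_a$ of left and right multiplication by $a$ on $L_2(\n)$. By \eqref{eq:lyapunov}, we obtain
\[
\phi''(t)\ge\langle(L_a+R_a)^{-1}z,z\rangle=\varphi(\gamma_kz)=I_k.
\]
Taylor's formula now proves \eqref{eq:entropy}.

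The right-hand side of \eqref{eq:entropy} telescopes. Since $\eta(a_0)\ge0$ and $\eta(\varepsilon+t)\le t(1+\log(1+t/\varepsilon))$ for $t\ge0$,
\begin{equation}\label{eq:budget}
\sum_kI_k\le2\big(1+\log(1+B2^{B+1})\big)\|f\|_1\le CB\|f\|_1.
\end{equation}
The $\gamma_k$ are orthogonal in $L_2(\n)$, so \eqref{eq:fisher} gives $\|G\|_2^2\le B^{-1}\sum_kI_k$. This proves (ii).

Finally, let $\Gamma=\sum_k\gamma_k^2$, so that $\sum_k|F_k|^2=|\Gamma^{1/2}f|^2$. By \eqref{eq:fisher} and \eqref{eq:budget}, $\|\Gamma^{1/2}f^{1/2}\|_2^2\le CB\|f\|_1$. If $1/s=1/r-1/2$, then
\[
\|f^{1/2}\|_s\le\|f\|_1^{1/s}\,2^{B(1-1/r)}\le2\|f\|_1^{1/s}.
\]
H\"older's inequality gives (iii).
\end{proof}

\section{Intermediate estimates}\label{sec:int}

Let $X=\{0,\dots,2^n-1\}$, and let $\Q_k$ consist of the dyadic intervals of length $2^k$. Consider a symbol $M$ on $X^2$ that vanishes on the diagonal, and put $M_k=M\1_{\Delta_k}$. Then
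\[
S_M=\sum_{k=1}^nS_{M_k},\qquad S_{M_k}=S_{M_k}\D_k=\D_kS_{M_k}.
\]
We use two conditions, where $2\le\Lambda\le\infty$.
\begin{enumerate}
\item[(D1)] For all $k$ and $x$, the functions $M_k(x,\cdot)$ and $M_k(\cdot,x)$, extended by zero to $\Z$, have total variation at most $1$.
\item[(D2)] If $(x,y),(x',y')\in\Delta_k$ and $x,x'$ lie in the same member of $\Q_{k-1}$, then
\[
|M(x,y)-M(x',y')|\le\Lambda2^{-k}(|x-x'|+|y-y'|).
\]
\end{enumerate}
Condition (D1) implies $|M|\le1$, and it is also satisfied by $M^*(x,y)=\overline{M(y,x)}$.

Three lemmas are needed. The first holds for any of the filtrations in Section \ref{sec:cz}. It is a version of Burkholder's inequality for concave functions \cite{Bu}; see \cite{JRWZ} for related noncommutative $L_p$-inequalities.

\begin{lem}\label{lem:log}
If $h_k\in\D_k\n$ for $1\le k\le n$, then
\[
\varphi\Big(\log\Big(1+\Big|\sum_kh_k\Big|^2\Big)\Big)\le2\,\varphi\Big(\log\Big(1+\sum_k|h_k|^2\Big)\Big).
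\]
\end{lem}

The second lemma is where the bounded variation of the symbol is used.

\begin{lem}\label{lem:column}
If $M$ satisfies {\rm(D1)}, then for arbitrary $F_1,\dots,F_n\in\n$,
\[
\Big\|\sum_kS_{M_k}F_k\Big\|_{1,\infty}+\Big\|\sum_kS_{M_k}(F_k^*)\Big\|_{1,\infty}\le C\Big\|\Big(\sum_k|F_k|^2\Big)^{1/2}\Big\|_1.
\]
\end{lem}

The third combines this with Lemma \ref{lem:window}.

\begin{lem}\label{lem:weak}
If $M$ satisfies {\rm(D1)} and {\rm(D2)} with $\Lambda<\infty$, then for every positive $f\in\n$,
\[
\|S_Mf\|_{1,\infty}\le C(\log\Lambda)^{1/2}\|f\|_1.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:log}]
Put $\sigma_k=\sum_{j\le k}|h_j|^2$ and $Y_k=1+|\sum_{j\le k}h_j|^2+\sigma_k$, with $\sigma_0=0$ and $Y_0=1$. Fix $k\ge1$ and let $w=|h_k|^2$. By \eqref{eq:parity},
\[
\tfrac12(Y_k+u_kY_ku_k)=Y_{k-1}+2w.
\]
The map $Y\mapsto\varphi(\log Y)$ is concave, and $Y_{k-1}+2tw\ge1+\sigma_{k-1}+tw$ for $t\ge0$. Hence
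\begin{align*}
\varphi(\log Y_k)-\varphi(\log Y_{k-1})
&\le\varphi(\log(Y_{k-1}+2w))-\varphi(\log Y_{k-1})\\
&=2\int_0^1\varphi\big(w(Y_{k-1}+2tw)^{-1}\big)\,dt\\
&\le2\int_0^1\varphi\big(w(1+\sigma_{k-1}+tw)^{-1}\big)\,dt\\
&=2\big[\varphi(\log(1+\sigma_k))-\varphi(\log(1+\sigma_{k-1}))\big].
\end{align*}
Sum over $k$ and use $Y_n\ge1+|\sum_kh_k|^2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:column}}
We use the weak type $(1,1)$ inequality for triangular truncation \cite{DDPS}: if $(P_i)$ is a finite family of mutually orthogonal projections in a semifinite von Neumann algebra, then
\begin{equation}\label{eq:triangular}
\Big\|\sum_{i\le j}P_izP_j\Big\|_{1,\infty}\le C\|z\|_1.
\end{equation}
It applies to a rectangular matrix over $\M$ whose rows and columns carry integer labels. Indeed, place the matrix in the off-diagonal corner of a square one, and let $P_i$ select the rows and the columns with label $i$.

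By (D1),
\[
M_k(x,y)=\sum_{t\le y}c_{k,x,t},\qquad \sum_t|c_{k,x,t}|\le1,
\]
where $c_{k,x,t}=M_k(x,t)-M_k(x,t-1)$. Write $c_{k,x,t}=\alpha_{k,x,t}\beta_{k,x,t}$ with $|\alpha_{k,x,t}|=|\beta_{k,x,t}|$. Stack the $F_k$ into a matrix $F$ with rows $(k,x)$ and columns $y$. In the same way, stack the $h_k=S_{M_k}F_k$ into a matrix $h$. Then $|F|^2=\sum_k|F_k|^2$ and $|h|^2=\sum_k|h_k|^2$.

Define scalar matrices $U$ and $W$ by
\[
(U\xi)_{k,x,t}=\beta_{k,x,t}\,\xi_{k,x},\qquad (W\zeta)_{k,x}=\sum_t\alpha_{k,x,t}\,\zeta_{k,x,t}.
\]
Both are contractions on $\ell_2$. Let $\mathcal T$ keep the entries in position $((k,x,t),y)$ with $t\le y$. Comparing entries gives
\begin{equation}\label{eq:factor}
h=W\,\mathcal T(UF).
\end{equation}
Thus $\|h\|_{1,\infty}\le C\|F\|_1$ by \eqref{eq:triangular}.

Since $h_k\in\D_k\n$, Lemma \ref{lem:log} applies to $(h_k/\lambda)$ and yields
\begin{align}
\varphi\Big(\Big|\sum_kh_k\Big|>\lambda\Big)&\le\frac2{\log2}\,\varphi\big(\log(1+|h|^2/\lambda^2)\big)\notag\\
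&=\frac2{\log2}\int_0^\infty\frac{2s}{\lambda^2+s^2}\,\varphi(|h|>s)\,ds\le\frac C\lambda\|h\|_{1,\infty}.\label{eq:logweak}
\end{align}
This bounds the first term in the lemma. The second sum is the adjoint of $\sum_kS_{M_k^*}F_k$, to which the same argument applies.\qed

\subsection{Proof of Lemma \ref{lem:weak}}
We first split the symbol according to its resolution. For $s\ge1$, let
\[
M_k^{[s]}(x,y)=M_k(x',y'),
\]
where $x'$ and $y'$ are the left endpoints of the members of $\Q_{(k-s)_+}$ containing $x$ and $y$. This symbol is supported in $\Delta_k$. The map $y\mapsto y'$ is nondecreasing, so $\sum_kM_k^{[s]}$ satisfies (D1).

Let $B=\lceil4\log_2\Lambda\rceil$ and $N_k^s=M_k^{[s]}-M_k^{[s-1]}$. Since $N_k^s=0$ for $s>k$,
\[
M_k=M_k^{[B]}+\sum_{B<s\le k}N_k^s.
\]
By (D2), $|N_k^s|\le2\Lambda2^{-s}$. Moreover,
\[
S_{N_k^s}z=\sum_{J\in\Q_{k-s}}\alpha_Jz\1_J,
\]
where $\alpha_J(x)$ is the value of $N_k^s(x,\cdot)$ on $J$. For each $x$, at most $2^s$ of these values are nonzero. Factor $z=z_1z_2$ with $\|z_1\|_2^2=\|z_2\|_2^2=\|z\|_1$. Then
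\begin{equation}\label{eq:tail}
\|S_{N_k^s}z\|_1\le\Big(\sum_J\|\alpha_Jz_1\|_2^2\Big)^{1/2}\Big(\sum_J\|z_2\1_J\|_2^2\Big)^{1/2}\le2\Lambda2^{-s/2}\|z\|_1.
\end{equation}

Now decompose $f$ as in \eqref{eq:hard}. Since $M$ vanishes on the diagonal, $S_Mf=S_Mg+S_Mb$. Let $N$ be $M_k^{[s]}$ or $N_k^s$. It is constant on products of members of $\Q_{(k-s)_+}$, so $S_N$ is a bimodule map over $\n_{(k-s)_+}$. Also, $S_N=S_N\E_m$ for $m\ge k$, and $q\le q_{a-1}$. Therefore
\begin{equation}\label{eq:module}
q(S_Nb)q=q\big(S_NZ(a,m)\big)q\qquad\text{if }a-1\le k-s\text{ and }k\le m\le n.
\end{equation}

For $1\le i\le\lceil n/B\rceil$, put $Z_i=Z\big((i-2)B+1,\min\{iB,n\}\big)$, and set $F_k=Z_i$ whenever $(i-1)B<k\le iB$. By \eqref{eq:module},
\[
q(S_Mb)q=q(H+E)q,
\]
where
\[
H=\sum_kS_{M_k^{[B]}}F_k,\qquad E=\sum_{s>B}\ \sum_{k=s}^nS_{N_k^s}Z(k-s+1,k).
\]

Each $Z_i$ occurs at most $B$ times among the $F_k$, and each index lies in at most two of the windows defining the $Z_i$. By Lemma \ref{lem:column}, the triangle inequality for the stacked matrix $F$, and Lemma \ref{lem:window},
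\[
\|H\|_{1,\infty}\le CB^{1/2}\sum_i\|Z_i\|_1\le CB^{1/2}\|f\|_1.
\]
Lemma \ref{lem:window} also gives $\sum_k\|Z(k-s+1,k)\|_1\le4s\|f\|_1$. Since $\Lambda\le2^{B/4}$, it follows from \eqref{eq:tail} that
\[
\|E\|_1\le8\sum_{s>B}s\Lambda2^{-s/2}\|f\|_1\le C\|f\|_1.
\]

For any $z$, the support of $z-qzq$ has trace at most $2\varphi(\1-q)$. Together with \eqref{eq:good}, this yields
\[
\varphi(|S_Mf|>3)\le\|g\|_2^2+2\varphi(\1-q)+\|H\|_{1,\infty}+\|E\|_1\le CB^{1/2}\|f\|_1.
\]
The lemma follows by homogeneity.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The function $\Phi$ is increasing and satisfies $t\le\Phi(t)$ and $\Phi(2t)\le C\Phi(t)$. It is therefore enough to prove
\begin{equation}\label{eq:goal}
\varphi(|S_Mf|>C)\le C\varphi(\Phi(|f|)).
\end{equation}
Compressions and spectral truncations do not increase the distribution function of $f$, and $S_M$ is continuous on $L_2(\n)$. We may thus assume that $\tau$ is finite and that $f$ is a bounded matrix with finitely many nonzero entries. After a translation, its indices lie in $[0,2^\nu)$ for some integer $\nu\geq1$. The distribution functions of the real and imaginary parts of $f$ are at most twice that of $f$, so we may also assume $f\ge0$.

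\subsection{Reduction to dyadic symbols}\label{sec:reduction}
The diagonal part of $M$ acts as a contraction on $L_1(\n)$. For the rest we use two dyadic grids.

Let $n=\nu+5$, $\alpha_0=0$ and $\alpha_1=2^n/3$. For $i\in\{0,1\}$ and $0\le j\le n$, the points of $\alpha_i+2^j\Z$ divide $\Z$ into intervals of $2^j$ integers. Each of these two grids is an integer translate of the standard one, and each has an interval $X^i$ of length $2^n$ containing $[0,2^\nu)$. Note that $\alpha_1\equiv\pm2^j/3$ modulo $2^j$.

Choose an even Lipschitz function $\psi$, supported in $\{1/2\le|t|\le2\}$, with $\sum_{k\ge0}\psi(2^{-k}t)=1$ for $|t|\ge1$. Choose a $1$-periodic Lipschitz function $0\le\rho_0\le1$ that vanishes where $\dist(t,\Z)\le1/10$ and equals $1$ where $\dist(t,\Z)\ge1/5$. Let $\rho_1=1-\rho_0$ and
\[
M^i(x,y)=\sum_{k=0}^{\nu}\rho_i(2^{-k-5}x)\,\psi(2^{-k}(x-y))\,M(x,y).
\]
Then $M=M^0+M^1$ at the off-diagonal points of $[0,2^\nu)^2$.

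On the support of the $k$-th summand of $M^i$,
\[
2^{k-1}<|x-y|<2^{k+1}<2^{k+5}/10\le\dist(x,\alpha_i+2^{k+5}\Z).
\]
Hence this summand is supported in $\Delta_k\cup\dots\cup\Delta_{k+5}$, where these sets refer to the $i$-th grid. By the product rule, it has total variation at most $C$ in either variable, and its unit increments are at most $C(1+\Lambda(M))2^{-k}$. At most six summands meet a given $\Delta_j$, and every row or column of $\Delta_j$ is an interval. So $M^i/C$ satisfies (D1) and (D2) on $X^i$, with $\Lambda=2+\Lambda(M)$.

Replacing $\Lambda(M)$ by $\Lambda$ changes $\Phi$ only by a bounded factor. It remains to prove \eqref{eq:goal} for the symbols of Section \ref{sec:int}.

\subsection{Estimate for dyadic symbols}\label{sec:dyadic}
Let $\mathscr B=\{2,4,8,\dots\}$, and write
\[
f=f^\flat+\sum_{B\in\mathscr B}f^B+f^\sharp,
\]
where
\[
f^\flat=f\chi_{[0,2]}(f),\qquad f^B=f\chi_{(2^{B/2},2^B]\cap(0,\Lambda]}(f),\qquad f^\sharp=f\chi_{(\Lambda,\infty)}(f).
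\]
The last term is absent if $\Lambda=\infty$. By the definition of $\Phi$,
\begin{equation}\label{eq:heights}
\|f^\flat\|_1+\sum_{B\in\mathscr B}B^{1/2}\|f^B\|_1+(\log\Lambda)^{1/2}\|f^\sharp\|_1\le C\varphi(\Phi(f)).
\end{equation}
Lemma \ref{lem:weak} gives
\[
\varphi(|S_Mf^\sharp|>1)\le C(\log\Lambda)^{1/2}\|f^\sharp\|_1.
\]

Apply Theorem \ref{thm:soft} to each $f^B$, obtaining $G^B$ and $F_k^B$. Put $G=f^\flat+\sum_BG^B$ and $F_k=\sum_BF_k^B$. Since $S_{M_k}=S_{M_k}\D_k$,
\begin{equation}\label{eq:split}
S_M(f-f^\sharp)=S_MG+\sum_kS_{M_k}F_k+\sum_kS_{M_k}(F_k^*).
\end{equation}
The series $\sum_{B\in\mathscr B}B^{-1/2}$ converges, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:G}
\|G\|_2^2\le2\|f^\flat\|_2^2+C\sum_BB^{1/2}\|G^B\|_2^2\le C\Big(\|f^\flat\|_1+\sum_BB^{1/2}\|f^B\|_1\Big).
\end{equation}
This controls $\varphi(|S_MG|>1)$. By Theorem \ref{thm:soft} (iii) with $r=1$,
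\[
\Big\|\Big(\sum_k|F_k|^2\Big)^{1/2}\Big\|_1\le C\sum_BB^{1/2}\|f^B\|_1,
\]
and Lemma \ref{lem:column} controls the other two terms in \eqref{eq:split}. Adding these estimates and using \eqref{eq:heights}, we obtain $\varphi(|S_Mf|>4)\le C\varphi(\Phi(f))$. This proves Theorem \ref{thm:main}.\qed

\subsection{Proof of the corollaries}\label{sec:cor}
Let $T$ be a linear contraction on $L_2$ such that, for some $\beta\ge0$,
\[
\varphi(|Tf|>\lambda)\le C\varphi\Big(\frac{|f|}\lambda\log^\beta\Big(e+\frac{|f|}\lambda\Big)\Big).
\]
Split $f$ at the height $|f|=\lambda$. Use this inequality for the upper part and the $L_2$-bound for the lower part, and integrate against $\lambda^{p-1}d\lambda$. For $1<p\le3/2$ we get
\begin{equation}\label{eq:interpolation}
\|Tf\|_p^p\le C_\beta\Big(\int_0^\infty e^{-(p-1)u}(1+u)^\beta\,du+\frac1{2-p}\Big)\|f\|_p^p\le\frac{C_\beta}{(p-1)^{\beta+1}}\|f\|_p^p.
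\end{equation}
With $\beta=1/2$, this proves Corollary \ref{cor:main} (i) for $p\le3/2$. The other exponents follow by interpolation with $L_2$ and by duality.

If $\M=\C$ and $\|f\|_1=1$, then $|f|\le1$. By \eqref{eq:main}, at most $C\lambda^{-1}\log^{1/2}(e+1/\lambda)$ singular values of $S_Mf$ exceed $\lambda$, and (ii) follows. Part (iii) is immediate from \eqref{eq:main}.

For Corollary \ref{cor:fourier} we use the transference argument of \cite{NR}. Given a trigonometric polynomial $f$, let $f^{(L)}=(\widehat f(x-y))_{0\le x,y<L}$. Then $S_Mf^{(L)}=(T_mf)^{(L)}$ and $\|f^{(L)}\|_\infty\le\|f\|_\infty$. For each integer $j\ge1$, all but a bounded number of the diagonal entries of $|f^{(L)}|^{2j}$ equal $\int_\T|f|^{2j}$. So the distribution of $|f^{(L)}|$ with respect to $L^{-1}\varphi$ converges weakly to that of $|f|$, and the same holds for $T_mf$. Divide the inequalities for $f^{(L)}$ by $L$ and let $L\to\infty$. This proves the corollary. It also shows, for any $m$, that
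\begin{equation}\label{eq:transfer}
\|T_m:L_p(\T)\to L_p(\T)\|\le\|S_M:L_p(\n)\to L_p(\n)\|\qquad(\M=\C).
\end{equation}

It remains to check optimality. For (i), this is Bourgain's example \cite{Bo89}, which is recalled in all dimensions at the end of the Appendix.

For (ii) and (iii), let $L=2^N$ with $N\ge5$. Let $M(x,y)=1$ if $x-y\in\{1,2,4,\dots,2^{N-1}\}$, and $M(x,y)=0$ otherwise. Then $V(M)\le C$ and $\Lambda(M)\le CL$. Let $f$ be the $L\times L$ matrix whose entries all equal $1/L$, so that $\|f\|_1=1$, and put $A=L\,S_Mf$. A nonzero integer has at most one representation as $2^a-2^b$, and therefore
\[
\operatorname{Tr}|A|^2\ge NL/2,\qquad \operatorname{Tr}|A|^4\le2N^2L.
\]
By the Paley--Zygmund inequality, at least $L/32$ singular values of $S_Mf$ are at least $\sqrt N/(2L)$. Hence the square root of the logarithm is needed in (ii), in (iii) and in \eqref{eq:main}.

\appendix
\section{Higher dimensions}

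We now take $\n=B(\ell_2(\Z^d))\bar\otimes\M$. A box is a product of intervals, and distances are measured in the $\ell_\infty$-norm. For a finitely supported function $v$ on $\Z^d$, let $\partial_lv(t)=v(t)-v(t-e_l)$ and
\[
\|v\|_{\mathrm{var}}=\sum_t|\partial_1\cdots\partial_dv(t)|.
\]
Following the one-parameter approach of \cite{CLM}, we measure a symbol by
\[
V_d(M)=\sup\big(\|M(x,\cdot)\1_R\|_{\mathrm{var}}+\|M(\cdot,x)\1_R\|_{\mathrm{var}}\big),
\]
where the supremum is over all $x\in\Z^d$ and all boxes $R$ with $\operatorname{diam}R\le\dist(x,R)$. For $d=1$, this is comparable to $V(M)$.

\begin{thm}\label{thm:d}
If $V_d(M)\le1$, then for $f\in L_1(\n)\cap L_2(\n)$ and $\lambda>0$,
\[
\varphi(|S_Mf|>\lambda)\le C\varphi\Big(\frac{|f|}\lambda\log^{d-1/2}\Big(e+\frac{|f|}\lambda\Big)\Big).
\]
Consequently, $\|S_M:L_p(\n)\to L_p(\n)\|\le C(p^2/(p-1))^{d+1/2}$ for $1<p<\infty$. Both exponents are optimal.
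\end{thm}

\begin{proof}
As before, we may assume that $\tau$ is finite and that $f$ is positive, bounded and supported on indices in $[0,2^\nu)^d$. The diagonal part of $M$ is harmless.

For $i\in\{0,1\}^d$, take the product of the grids $i_1,\dots,i_d$ of Section \ref{sec:reduction}. Pass from cubes of side $2^k$ to cubes of side $2^{k+1}$ in $d$ steps, by merging pairs of boxes in one coordinate at a time. The resulting partitions are of the type considered in Section \ref{sec:cz}.

Let $\Omega_k^0=\{t\in\Z:\dist(t,2^{k+5}\Z)\ge2^{k+5}/5\}$ and $\Omega_k^1=\Z\setminus\Omega_k^0$. Off the diagonal, $M$ is the sum of the $2^d$ symbols
\[
M^i(x,y)=\sum_{k=0}^\nu M(x,y)\,\1_{\{2^k\le|x-y|<2^{k+1}\}}\prod_{l=1}^d\1_{\Omega_k^{i_l}}(x_l).
\]
The $k$-th summand is supported in the sets $\Delta_j$ with $dk<j\le d(k+5)$. In each row and column of such a $\Delta_j$, its cutoff is the indicator of a bounded number of disjoint boxes of the kind allowed in the definition of $V_d$. We may therefore assume that (D1) holds, with $\|\cdot\|_{\mathrm{var}}$ in place of the total variation.

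Define $f^\flat$, $f^B$, $G$, $F_k^B$ and $F_k$ as in Section \ref{sec:dyadic}, with $\Lambda=\infty$. Then \eqref{eq:split} and \eqref{eq:G} still hold. Since $M^*$ also satisfies (D1), it suffices to prove
\begin{equation}\label{eq:goal-d}
\varphi\Big(\Big|\sum_kS_{M_k}F_k\Big|>1\Big)\le CK,\qquad K=\sum_{B\in\mathscr B}B^{d-1/2}\|f^B\|_1.
\end{equation}

Take $c_{k,x,t}=\partial_1\cdots\partial_dM_k(x,\cdot)(t)$. Then $M_k(x,y)$ is the sum of $c_{k,x,t}$ over the $t$ with $t_l\le y_l$ for all $l$. So \eqref{eq:factor} becomes
\[
h=W\mathcal T_1\cdots\mathcal T_d(UF),
\]
where $\mathcal T_l$ keeps the entries with $t_l\le y_l$. By \eqref{eq:triangular} and \eqref{eq:interpolation} with $\beta=0$, each $\mathcal T_l$ has norm at most $CB$ on $L_r$ when $r=1+1/B$. Let $F^B$ be the matrix obtained by stacking the $F_k^B$, and put $A^B=\mathcal T_2\cdots\mathcal T_d(UF^B)$. Theorem \ref{thm:soft} (iii) and the bound $B^{1/B}\le2$ give
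\[
\|A^B\|_r^r\le CB^{d-1/2}\|f^B\|_1.
\]

Split $A^B=A_1^B+A_2^B$, where $A_1^B=A^B\chi_{(1/B,\infty)}(|A^B|)$. Then
\[
\|A_1^B\|_1\le2\|A^B\|_r^r,\qquad \|A_2^B\|_2^2\le2B^{-1}\|A^B\|_r^r.
\]
Let $h'=W\mathcal T_1(\sum_BA_1^B)$ and $h''=W\mathcal T_1(\sum_BA_2^B)$, so that $h=h'+h''$. By \eqref{eq:triangular} and the Cauchy--Schwarz inequality,
\[
\|h'\|_{1,\infty}+\|h''\|_2^2\le CK.
\]
Since $\varphi(|h|>2s)\le\varphi(|h'|>s)+\varphi(|h''|>s)$, the integral in \eqref{eq:logweak} with $\lambda=1$ is at most $CK$. This proves \eqref{eq:goal-d}. The $L_p$-bound follows from \eqref{eq:interpolation}, interpolation and duality.

For optimality, let $p$ be close to $1$ and $N=\lfloor1/(p-1)\rfloor$. Let $f$ be a product of de la Vall\'ee Poussin kernels on $\T^d$ with $\widehat f=1$ on $[-2^N,2^N]^d$, $\|f\|_1\le C$ and $\|f\|_\infty\le C2^{Nd}$. Then $\|f\|_p\le C$. For signs $\epsilon_k$, put
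\[
m_\epsilon=\sum_{k=0}^{N-1}\epsilon_k\1_{[2^k,2^{k+1})^d}.
\]
The corresponding Toeplitz symbols satisfy $V_d\le C$. Let
\[
\Sigma(\theta)=\sum_{k=0}^{N-1}\prod_{l=1}^d\sin^2(\pi2^k\theta_l).
\]
Since $\Sigma\le N$, we have $\Sigma^{1/2}\ge N^{-1/2}\Sigma$. By Khintchine's inequality,
\begin{align*}
C\,\mathbb E_\epsilon\|T_{m_\epsilon}f\|_1&\ge\int_{(0,1/2)^d}\frac{\Sigma(\theta)^{1/2}}{\theta_1\cdots\theta_d}\,d\theta\\
&\ge N^{-1/2}\sum_{k=0}^{N-1}\Big(\int_0^{1/2}\frac{\sin^2(\pi2^kt)}t\,dt\Big)^d\ge\frac{N^{d+1/2}}C.
\end{align*}
Thus some $T_{m_\epsilon}$ has norm at least $C^{-1}(p-1)^{-d-1/2}$ on $L_p(\T^d)$. The proof of \eqref{eq:transfer} applies equally on $\T^d$, and gives the same lower bound for the Schur multiplier. Duality gives the lower bound for large $p$. By \eqref{eq:interpolation}, the exponent $d-1/2$ cannot be lowered either.
\end{proof}

\begin{thebibliography}{HWWX26}

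\bibitem[BCPV24]{BCPV} O. Bakas, V. Ciccone, I. Parissis and M. Vitturi, \emph{Endpoint estimates for higher order Marcinkiewicz multipliers}, preprint, 2024.

\bibitem[Bou86]{Bo86} J. Bourgain, \emph{Vector-valued singular integrals and the $H^1$--BMO duality}, Probability theory and harmonic analysis (Cleveland, 1983), Dekker, 1986, 1--19.

\bibitem[Bou89]{Bo89} J. Bourgain, \emph{On the behavior of the constant in the Littlewood--Paley inequality}, Geometric aspects of functional analysis (1987--88), Lecture Notes in Math. 1376, Springer, 1989, 202--208.

\bibitem[Bur73]{Bu} D. L. Burkholder, \emph{Distribution function inequalities for martingales}, Ann. Probab. 1 (1973), 19--42.

\bibitem[CCP22]{CCP} L. Cadilhac, J. M. Conde-Alonso and J. Parcet, \emph{Spectral multipliers in group algebras and noncommutative Calder\'on--Zygmund theory}, J. Math. Pures Appl. 163 (2022), 450--472.

\bibitem[CLW26]{CLW} J. Cao, W. Li and L. Wu, \emph{Weak type $(1,1)$ estimates for noncommutative rough singular integrals}, arXiv:2610.15633.

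\bibitem[CWW85]{CWW} S.-Y. A. Chang, J. M. Wilson and T. H. Wolff, \emph{Some weighted norm inequalities concerning the Schr\"odinger operators}, Comment. Math. Helv. 60 (1985), 217--246.

\bibitem[CLM25]{CLM} C. Y. Chuah, Z.-C. Liu and T. Mei, \emph{A Marcinkiewicz multiplier theory for Schur multipliers}, Anal. PDE 18 (2025).

\bibitem[CGPT23]{CGPT} J. M. Conde-Alonso, A. M. Gonz\'alez-P\'erez, J. Parcet and E. Tablate, \emph{Schur multipliers in Schatten--von Neumann classes}, Ann. of Math. 198 (2023), 1229--1260.

\bibitem[Cuc71]{Cu} I. Cuculescu, \emph{Martingales on von Neumann algebras}, J. Multivariate Anal. 1 (1971), 17--27.

\bibitem[DDPS99]{DDPS} P. G. Dodds, T. K. Dodds, B. de Pagter and F. A. Sukochev, \emph{Lipschitz continuity of the absolute value in preduals of semifinite factors}, Integral Equations Operator Theory 34 (1999), 28--44.

\bibitem[FK86]{FK} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. 123 (1986), 269--300.

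\bibitem[HWWX26]{HWWX} G. Hong, L. Wang, X. Wang and B. Xu, \emph{A noncommutative weak $L_1$-estimate for rough singular integrals}, arXiv:2610.25339.

\bibitem[JRWZ20]{JRWZ} Y. Jiao, N. Randrianantoanina, L. Wu and D. Zhou, \emph{Square functions for noncommutative differentially subordinate martingales}, Comm. Math. Phys. 374 (2020), 975--1019.

\bibitem[JZ15]{JZ} M. Junge and Q. Zeng, \emph{Noncommutative martingale deviation and Poincar\'e type inequalities with applications}, Probab. Theory Related Fields 161 (2015), 449--507.

\bibitem[Lai26]{Lai} X. Lai, \emph{Weak type $(1,1)$ boundedness of noncommutative singular integral operators with rough kernels}, arXiv:2609.38671.

\bibitem[Mar39]{Ma} J. Marcinkiewicz, \emph{Sur les multiplicateurs des s\'eries de Fourier}, Studia Math. 8 (1939), 78--91.

\bibitem[NR11]{NR} S. Neuwirth and \'E. Ricard, \emph{Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group}, Canad. J. Math. 63 (2011), 1161--1187.

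\bibitem[Par09]{Pa09} J. Parcet, \emph{Pseudo-localization of singular integrals and noncommutative Calder\'on--Zygmund theory}, J. Funct. Anal. 256 (2009), 509--593.

\bibitem[Par26]{Pa26} J. Parcet, \emph{The impact of Schur multipliers in harmonic analysis and operator algebras}, Proceedings of the ICM 2026, Vol. 4, 730--750.

\bibitem[Pet96]{Pe} D. Petz, \emph{Monotone metrics on matrix spaces}, Linear Algebra Appl. 244 (1996), 81--96.

\bibitem[TW01]{TW} T. Tao and J. Wright, \emph{Endpoint multiplier theorems of Marcinkiewicz type}, Rev. Mat. Iberoamericana 17 (2001), 521--558.

\bibitem[Tia26]{Ti} Y. Tian, \emph{Weak $(1,1)$ Schur multipliers and the H\"ormander--Mikhlin--Schur theorem}, arXiv:2610.20339.

\bibitem[Tro11]{Tr} J. A. Tropp, \emph{Freedman's inequality for matrix martingales}, Electron. Commun. Probab. 16 (2011), 262--270.

\end{thebibliography}

\end{document}
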